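\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corollary}[theo]{Corollary}
\newtheorem{definition}[theo]{Definition}

\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\eps}{\varepsilon}

\title{Prime and simple diffeomorphisms: the disc, the sphere and other manifolds with a circle action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct weakly mixing, area-preserving $C^\infty$ diffeomorphisms of the disc and of the sphere which have no non-trivial measurable factor. They are simple in the sense of Veech, and we compute their self-joinings and their centralizer. The construction works on every compact connected manifold of dimension at least two with a volume-preserving circle action. It gives simplicity for every Liouville rotation number, and primeness for an explicit residual set of rotation numbers. We also obtain real-analytic examples, which are prime on the two-torus and simple on the sphere.
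\end{abstract}

\maketitle

\section{Introduction}

An automorphism of a probability space is \emph{prime} if its only factors are itself and the one-point system. Most of the known weakly mixing prime automorphisms are recognized through their self-joinings. This is the case for Rudolph's map with minimal self-joinings~\cite{Rudolph} and for Chacon's map~\cite{JRS}. Veech~\cite{Veech} isolated the more flexible property of \emph{simplicity}, under which the factors correspond to compact subgroups of the centralizer. Del Junco and Rudolph developed its theory~\cite{JR1} and built a rank-one map which is rigid, simple and prime~\cite{JR2}. An account of the known prime systems can be found in~\cite{CK}.

Both properties occur in smooth dynamics. By Ratner's work~\cite{Ratner}, suitable horocycle flows have minimal self-joinings, and their time-one maps are simple and prime. This leads to a case of the smooth realization problem, in the form stressed by Fayad and Katok~\cite{FK14}: on which manifolds do these properties occur? To our knowledge no example was known on the disc or on the sphere. A prime map has zero entropy, and on these surfaces the main source of ergodic maps of zero entropy is the approximation by conjugation method of Anosov and Katok~\cite{AK,FK04}. It has produced weak mixing for every Liouville rotation number~\cite{FS}, real-analytic examples~\cite{Berger,Delaporte}, and recently mixing~\cite{WYZ}. In its classical form, however, it never produces a prime map: each denominator divides the next one, and the limit commutes with a diffeomorphism of finite order.

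We settle the problem for every compact connected manifold of dimension at least two with an effective volume-preserving circle action $(R_t)$. For every Liouville number $\alpha$, weakly mixing simple diffeomorphisms are dense in the $C^\infty$ closure of the conjugates of $R_\alpha$. So are prime ones, provided that for each prime number $\ell$ the Liouville approximations of $\alpha$ can be taken with denominators not divisible by $\ell$ (Theorem~\ref{thm:smooth}). In particular the disc and the sphere carry prime diffeomorphisms (Corollary~\ref{cor:disc}). They also carry simple diffeomorphisms without any prime factor (Corollary~\ref{cor:noprime}). In the real-analytic category we get a prime map of the two-torus (Theorem~\ref{thm:torus}), and simple maps of the sphere, the disc and the annulus (Theorem~\ref{thm:sphere}). We do not obtain primeness for these last three examples.

All these maps are isomorphic to members of one explicit family of rank-one automorphisms of the circle (Theorem~\ref{thm:iso}), whose self-joinings can be listed (Theorem~\ref{thm:joinings}). If $p_n/q_n$ are the rational numbers used in the construction, the centralizer is the group of all $t\in\RR/\ZZ$ with $\sum_n\|q_nt\|<\infty$. The proper non-trivial factors correspond to the integers $d\ge2$ which divide almost all the $q_n$ (Corollary~\ref{cor:factors}).

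Several ingredients come from earlier work. Detecting the product measure by a relative shift of two orbits is the idea of~\cite{JRS}, and the alternative between a summable and a non-summable sequence of such shifts is close to the one in~\cite{JR2}. We study an ergodic joining through the offset of the two coordinates in a tower, conditioning it on almost invariant sets, as in~\cite{JRR}. Our conjugacies follow the pattern of Fayad and Saprykina~\cite{FS}, a rearrangement of each fundamental domain followed by a shear; the new point is the choice of the shear. The closest earlier computation of a centralizer is due to Foreman and Weiss~\cite{FW2}, who describe by a summability condition the central values of circular systems. Those systems have a rotation factor, so they are neither weakly mixing nor prime.

\section{Preliminaries and notation}

\subsection*{Simple automorphisms}
Let $S$ be an ergodic automorphism of a Lebesgue probability space $(X,\lambda)$. A \emph{self-joining} of $S$ is an $S\times S$-invariant probability measure on $X\times X$ whose two marginals equal $\lambda$. Self-joinings of higher order are defined in the same way. The \emph{centralizer} $C(S)$ is the group of automorphisms commuting with $S$, with the weak topology. We say that $S$ is \emph{$2$-simple} if every ergodic self-joining is $\lambda\times\lambda$ or is carried by the graph of an element of $C(S)$. It is \emph{simple} if, in every ergodic self-joining of finite order, the coordinates split into independent groups, the coordinates in each group being images of one another under $C(S)$. We shall use two classical theorems.
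\begin{itemize}
\item (Veech~\cite{Veech}; see also~\cite{JR1}.) If $S$ is weakly mixing and $2$-simple, every non-trivial factor of $S$ is the $\sigma$-algebra of the sets fixed by some compact subgroup of $C(S)$.
\item (Host~\cite{Host}.) If $S$ is weakly mixing and has singular spectrum, every self-joining of finite order with pairwise independent coordinates is the product measure.
\end{itemize}

The next lemma is a form of the conditioning argument used in~\cite{JRR}.

\begin{lemma}\label{lem:invariant}
Let $U$ be an ergodic automorphism of a probability space $(Y,\nu)$, and let $(W_n)$ be sets with $\nu(W_n\vartriangle U^{-1}W_n)\to0$. Then $\nu(C\cap W_n)-\nu(C)\nu(W_n)\to0$ for every measurable set $C$.
\end{lemma}

\begin{proof}
Any weak limit in $L^2(\nu)$ of the functions $1_{W_n}-\nu(W_n)$ is $U$-invariant and has zero mean. Hence it vanishes.
\end{proof}

\subsection*{Subsets of the circle}
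From now on $\lambda$ is the Lebesgue measure on $\TT=\RR/\ZZ$, and $\|t\|$ is the distance from $t$ to $0$. We write $\chi:\TT\to\{0,1\}$ for the indicator function of $[1/2,1)$. For every $\tau\in\TT$,
\begin{equation}\label{eq:chi}
\lambda\{s:\chi(s+\tau)-\chi(s)=1\}=\lambda\{s:\chi(s+\tau)-\chi(s)=-1\}=\|\tau\|.
\end{equation}
Fractions $p/q$ are always irreducible.

\begin{lemma}\label{lem:arcs}
Let $D\subset\TT$ have at most $b$ boundary points.
\begin{enumerate}
\item[(a)] For all $s\in\TT$, $\lambda\bigl(D\vartriangle(D+s)\bigr)\le b\|s\|$.
\item[(b)] If $J+1/q=J$, then $|\lambda(D\cap J)-\lambda(D)\lambda(J)|\le b/q$.
\item[(c)] If $\|\alpha-p/q\|\le q^{-2}$, then for all $v\in\TT$
$$\Bigl|\frac1q\,\#\{0\le i<q: v+i\alpha\in D\}-\lambda(D)\Bigr|\le\frac{3b}q.$$
\end{enumerate}
\end{lemma}

\begin{proof}
If exactly one of $v$ and $v-s$ is in $D$, the short arc between them contains a boundary point. This gives~(a). For~(b), cut $\TT$ into $q$ arcs of length $1/q$. The set $J$ has relative measure $\lambda(J)$ in each of them, and $D$ is trivial on the interior of all but $b$ of them. For~(c), the points $v+ip/q$ are the left endpoints of such a subdivision, and $v+i\alpha$ is within $1/q$ of $v+ip/q$. At most $3b$ of these endpoints are within $1/q$ of the boundary of $D$. For the others, $v+i\alpha\in D$ exactly when the corresponding arc lies in $D$.
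\end{proof}

\section{A family of rank-one automorphisms}\label{sec:model}

\begin{definition}
A sequence $\alpha_n=p_n/q_n$ $(n\ge1)$ converging to $\alpha\in\TT$ is \emph{fast} if $q_1\ge2$ and, for all $n$,
$$q_{n+1}\ge q_n^2,\qquad \|\alpha-\alpha_n\|\le q_n^{-4}.$$
\end{definition}

Fix a fast sequence. The numbers $\kappa_n:=q_{n-1}/q_n$ are summable. Define
$$f_n(v):=v+\alpha_n\,\chi(q_nv),\qquad v\in\TT.$$
Since $q_nf_n(v)=q_nv$, this map is a bijection, with inverse $v\mapsto v-\alpha_n\chi(q_nv)$. It is a translation on each of the $2q_n$ arcs $[j/2q_n,(j+1)/2q_n)$, so it preserves $\lambda$.

Our space is $X=\TT$. We equip it with a sequence of measure-preserving bijections $u_n:X\to\TT$, regarded as coordinates, by setting $u_1:=\Id$ and $u_{n+1}:=f_n^{-1}\circ u_n$. Thus
\begin{equation}\label{eq:u}
u_n=u_{n+1}+\alpha_n\,\chi(q_nu_{n+1}),\qquad q_nu_n=q_nu_{n+1}.
\end{equation}
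For $A\subset X$ and for a function $F$ on $X$, we put $A_n:=u_n(A)$ and $F_n:=F\circ u_n^{-1}$.

\begin{lemma}\label{lem:coordinates}
Let $n\ge2$.
\begin{enumerate}
\item[(a)] There is a set $Z_n$ of at most $4q_{n-1}$ points such that, on each arc of $\TT\setminus Z_n$, all the maps $u_j\circ u_n^{-1}$ $(j\le n)$ are translations.
\item[(b)] If $A$ is an arc, $A_n$ has at most $5q_{n-1}$ boundary points.
\item[(c)] If $F\in L^2(X)$, then $\sup_{\|s\|\le1/q_n}\|F_n(\cdot+s)-F_n\|_2\to0$ as $n\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $Z_1=\emptyset$, and let $Z_{n+1}$ consist of $f_n^{-1}(Z_n)$ and of the points $j/2q_n$. Since $q_1+\dots+q_{n-1}\le2q_{n-1}$, this proves~(a). A boundary point of $A_n$ either lies in $Z_n$ or is the image of an endpoint of $A$, whence~(b). By~(b) and Lemma~\ref{lem:arcs}(a), assertion~(c) holds for indicator functions of arcs. These span a dense subspace of $L^2(X)$.
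\end{proof}

\subsection*{The action of $\Gamma$}
Consider the group
$$\Gamma:=\Bigl\{t\in\TT:\ \sum_n\|q_nt\|<\infty\Bigr\}.$$
It contains $\alpha$, because $\|q_n\alpha\|\le q_n^{-3}$. For $t\in\TT$, let $S_{t,n}$ be the automorphism $x\mapsto u_n^{-1}(u_n(x)+t)$ of $X$, and let
$$V_n(t):=\{x:\ \chi(q_nu_n(x)+q_nt)\ne\chi(q_nu_n(x))\}.$$
By~\eqref{eq:chi}, $\lambda(V_n(t))=2\|q_nt\|$. By~\eqref{eq:u}, $S_{t,n+1}=S_{t,n}$ outside $V_n(t)$. Hence, for $t\in\Gamma$, the sequence $S_{t,n}x$ is eventually constant for almost every $x$. We call its limit $S_tx$. The map $S_t$ preserves $\lambda$, and it is characterized by
\begin{equation}\label{eq:St}
u_n(S_tx)=u_n(x)+t\quad\text{for all large $n$, almost everywhere.}
\end{equation}
It follows that $t\mapsto S_t$ is a free action of $\Gamma$.

\begin{definition}
The \emph{model} associated with the fast sequence $(\alpha_n)$ is the automorphism $S:=S_\alpha$ of $(X,\lambda)$.
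\end{definition}

Let $G_n$ be the complement of $\bigcup_{k\ge n}V_k(\alpha)$. Then $\lambda(X\setminus G_n)\le4q_n^{-3}$, and for $x\in G_n$ and $k\ge n$
\begin{equation}\label{eq:G}
u_k(Sx)=u_k(x)+\alpha,\qquad \chi(q_ku_k(Sx))=\chi(q_ku_k(x)).
\end{equation}
Let also $G_n^*:=\bigcap_{0\le i<q_n}S^{-i}G_n$. Then $\lambda(X\setminus G_n^*)\le4q_n^{-2}$, and on $G_n^*$
\begin{equation}\label{eq:Gstar}
u_n(S^ix)=u_n(x)+i\alpha\qquad(0\le i\le q_n).
\end{equation}
From~\eqref{eq:G} and Lemma~\ref{lem:coordinates}(c) we get, for bounded $F$ and $\|s_n\|\le1/q_n$,
\begin{equation}\label{eq:small}
F_n(u_n+s_n)\to F\quad\text{and}\quad F_n(u_n+\alpha+s_n)\to F\circ S\qquad\text{in }L^2(X).
\end{equation}

\begin{lemma}\label{lem:BC}
If almost every $x$ belongs to only finitely many of the sets $V_n(t)$, then $t\in\Gamma$.
\end{lemma}

\begin{proof}
For $2\le j\le n$, let $P_{j,n}$ be the complement of $\bigcup_{j\le k<n}V_k(t)$, and let $b_n$ be the number of boundary points of $u_n(P_{j,n})$. Passing from $n$ to $n+1$ can only create boundary points $v$ at which $q_nv$ or $q_nv+q_nt$ lies in $\{0,1/2\}$. Hence $b_{n+1}\le b_n+4q_n$, and $b_n\le8q_{n-1}$. The set $u_n(V_n(t))$ is invariant under translation by $1/q_n$, so Lemma~\ref{lem:arcs}(b) gives
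$$\lambda(P_{j,n+1})\le(1-2\|q_nt\|)\,\lambda(P_{j,n})+8\kappa_n.$$
If $t\notin\Gamma$, we deduce that $\lambda\bigl(\bigcap_nP_{j,n}\bigr)\le8\sum_{n\ge j}\kappa_n$, which tends to $0$ as $j\to\infty$. But by assumption the sets $\bigcap_nP_{j,n}$ increase with $j$ to a set of full measure.
\end{proof}

\begin{lemma}\label{lem:wm}
The model $S$ has rank one, is rigid and is weakly mixing.
\end{lemma}

\begin{proof}
Let $A$ be an arc. By~\eqref{eq:Gstar} and Lemmas~\ref{lem:arcs}(c) and~\ref{lem:coordinates}(b), the average $q_n^{-1}\sum_{i<q_n}1_A\circ S^i$ is within $15\kappa_n$ of $\lambda(A)$ on $G_n^*$. Hence $S$ is ergodic.

Let $E_n$ be the set of $x\in G_n^*$ with $u_n(x)\in[q_n^{-2},q_n^{-1}-q_n^{-2}]$. Then $q_n\lambda(E_n)\to1$. For $0\le i<q_n$, the set $S^iE_n$ is contained in $u_n^{-1}\bigl(i\alpha_n+[0,1/q_n)\bigr)$. These last sets form a partition of $X$, which approximates any arc up to measure $5\kappa_n$. So $S$ has rank one. By~\eqref{eq:Gstar} and~\eqref{eq:small}, $S^{q_n}\to\Id$, so $S$ is rigid.

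Suppose that $F\circ S=zF$ with $|F|=1$. Choose $0\le j_n<q_{n+1}$ such that $j_n\alpha_{n+1}$ is within $1/q_{n+1}$ of $1/4q_n$, and put $s_n:=j_n\alpha$. Then $q_ns_n\to1/4$, and for large $n$ both $\|s_n\|$ and $\|s_n+\alpha_n-\alpha\|$ are at most $1/q_n$. On $G_{n+1}^*$, equations~\eqref{eq:Gstar} and~\eqref{eq:u} give
$$u_n\circ S^{j_n}=u_n+s_n+\alpha_n\zeta_n,\qquad \zeta_n:=\chi(q_nu_n+q_ns_n)-\chi(q_nu_n).$$
By~\eqref{eq:chi}, $\lambda(\zeta_n=0)\to1/2$ and $\lambda(\zeta_n=1)\to1/4$. By~\eqref{eq:small}, the function $z^{j_n}F=F\circ S^{j_n}$ is close in $L^2$ to $F$ on $\{\zeta_n=0\}$, and to $zF$ on $\{\zeta_n=1\}$. Therefore $z^{j_n}$ tends both to $1$ and to $z$. So $z=1$, and $F$ is constant.
\end{proof}

\section{Self-joinings and factors}

For $(x,y)\in X\times X$ we define the \emph{offsets} and the \emph{jumps}
$$t_n:=u_n(y)-u_n(x),\qquad \xi_n:=\chi(q_nu_n(y))-\chi(q_nu_n(x))\in\{-1,0,1\}.$$
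By~\eqref{eq:u},
\begin{equation}\label{eq:offset}
t_n=t_{n+1}+\alpha_n\xi_n,\qquad \xi_n=\chi(q_nu_{n+1}(x)+q_nt_{n+1})-\chi(q_nu_{n+1}(x)).
\end{equation}
Put $\omega_n:=(t_k,\xi_k)_{k\ge n}$. By~\eqref{eq:G},
\begin{equation}\label{eq:omega}
\omega_n(Sx,Sy)=\omega_n(x,y)\qquad\text{on }G_n\times G_n.
\end{equation}
The next lemma says that, under any self-joining, $u_n(x)$ is almost independent of~$\omega_n$.

\begin{lemma}[Equidistribution Lemma]\label{lem:equi}
Let $\nu$ be a self-joining of $S$, and let $\omega\mapsto D(\omega)$ be a Borel family of subsets of $\TT$, each with at most $b$ boundary points. Then
$$\Bigl|\nu\bigl\{u_n(x)\in D(\omega_n)\bigr\}-\int\lambda\bigl(D(\omega_n)\bigr)\,d\nu\Bigr|\le\frac{3b}{q_n}+\frac8{q_n^2}.$$
\end{lemma}

\begin{proof}
By invariance of $\nu$, the first term is the integral of
$$\frac1{q_n}\,\#\bigl\{0\le i<q_n:\ u_n(S^ix)\in D(\omega_n(S^ix,S^iy))\bigr\}.$$
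On $G_n^*\times G_n^*$, this is within $3b/q_n$ of $\lambda(D(\omega_n(x,y)))$, by~\eqref{eq:Gstar}, \eqref{eq:omega} and Lemma~\ref{lem:arcs}(c). The complement of $G_n^*\times G_n^*$ has $\nu$-measure at most $8q_n^{-2}$.
\end{proof}

\begin{theo}\label{thm:joinings}
Every ergodic self-joining $\nu$ of the model $S$ is either $\lambda\times\lambda$, or is carried by the graph of $S_t$ for some $t\in\Gamma$.
\end{theo}

\begin{proof}
By~\eqref{eq:omega}, the event that $\xi_n=0$ for all large $n$ is invariant. So it has measure $0$ or $1$.

\smallskip
\emph{First case: there are almost surely finitely many non-zero jumps.} By~\eqref{eq:offset}, the sequence $(t_n)$ is eventually constant. Its limit is an invariant function, hence is almost surely equal to a constant $t$. So, for almost every $(x,y)$ and all large $n$, we have $y=S_{t,n}x$ and $\xi_n=0$. The second equality then means that $x\notin V_n(t)$. Lemma~\ref{lem:BC} gives $t\in\Gamma$, and $y=S_tx$ almost surely.

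\smallskip
\emph{Second case: there are almost surely infinitely many non-zero jumps.} We sort the pairs $(x,y)$ according to the sign of the last non-zero jump in a long range of indices. The two signs turn out to play symmetric roles, up to a shift of $y$ by $S^2$.

For each $n\ge2$, choose $N=N(n)>n$ such that $\nu(\xi_n=\dots=\xi_N=0)<1/n$. For $n\le k\le N$, set
$$L_k:=\{\xi_l=0\text{ for }k<l\le N\},\qquad E_k^\pm:=L_k\cap\{\xi_k=\pm1\}.$$
The sets $E_k^\pm$ are pairwise disjoint. Their unions $W_n^\pm:=\bigsqcup_{k=n}^NE_k^\pm$ satisfy
\begin{equation}\label{eq:total}
\nu(W_n^+)+\nu(W_n^-)\to1.
\end{equation}
Let $A$ and $B$ be arcs, possibly equal to $X$, and put
$$C_k:=\{(x,y):\ x\in A,\ u_k(x)+t_{k+1}\in B_k\}.$$
We estimate $\nu(C_k\cap E_k^\pm)$ in two ways. All implied constants are absolute.

For $t\in\TT$, let
$$I(t):=A_k\cap(B_k-t),\qquad J^\pm(t):=\{v:\ \chi(q_kv+q_kt)-\chi(q_kv)=\pm1\}.$$
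The set $I(t)$ has at most $10q_{k-1}$ boundary points. The set $J^\pm(t)$ has at most $2q_k$ boundary points and has measure $\|q_kt\|$. It is invariant under $f_k$ and under translation by $1/q_k$. Hence
$$D^\pm(t):=f_k^{-1}\bigl(I(t)\cap J^\pm(t)\bigr)=f_k^{-1}\bigl(I(t)\bigr)\cap J^\pm(t)$$
has at most $10q_{k-1}+4q_k\le9q_k$ boundary points, and by Lemma~\ref{lem:arcs}(b)
$$\lambda(D^\pm(t))=\|q_kt\|\,\lambda(I(t))+O(\kappa_k).$$
By~\eqref{eq:u} and~\eqref{eq:offset},
$$C_k\cap E_k^\pm=L_k\cap\{u_{k+1}(x)\in D^\pm(t_{k+1})\}.$$
Both $L_k$ and $t_{k+1}$ are determined by $\omega_{k+1}$. We apply the Equidistribution Lemma at rank $k+1$, with the family equal to $D^\pm(t_{k+1})$ on $L_k$ and empty elsewhere. It gives
\begin{equation}\label{eq:first}
\nu(C_k\cap E_k^\pm)=\int_{L_k}\|q_kt_{k+1}\|\,\lambda\bigl(I(t_{k+1})\bigr)\,d\nu+O(\kappa_k+\kappa_{k+1}).
\end{equation}
The integral does not depend on the sign.

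On the other hand, on $E_k^\pm$ we have $u_k(x)+t_{k+1}=u_k(y)\mp\alpha_k$, by~\eqref{eq:offset}. By~\eqref{eq:G} and Lemma~\ref{lem:arcs}(a), the set $\{y: u_k(y)\mp\alpha_k\in B_k\}$ differs from $S^{\pm1}B$ by a set of measure at most $4q_k^{-3}+5q_{k-1}\|\alpha-\alpha_k\|$. Therefore
\begin{equation}\label{eq:second}
\nu(C_k\cap E_k^\pm)=\nu\bigl((A\times S^{\pm1}B)\cap E_k^\pm\bigr)+O(\kappa_k).
\end{equation}

We sum~\eqref{eq:first} and~\eqref{eq:second} over $n\le k\le N$. Since $\sum\kappa_k<\infty$, we obtain
\begin{equation}\label{eq:symmetry}
\nu\bigl((A\times SB)\cap W_n^+\bigr)-\nu\bigl((A\times S^{-1}B)\cap W_n^-\bigr)\xrightarrow[n\to\infty]{}0.
\end{equation}
With $A=B=X$, this and~\eqref{eq:total} show that $\nu(W_n^\pm)\to1/2$. The sets $W_n^\pm$ are determined by $\omega_n$, so by~\eqref{eq:omega} they satisfy the assumption of Lemma~\ref{lem:invariant} for $U=S\times S$. Thus~\eqref{eq:symmetry} becomes
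$$\nu(A\times SB)=\nu(A\times S^{-1}B)\qquad\text{for all arcs }A,B.$$
So $\nu$ is invariant under $\Id\times S^2$. Since $S^2$ is ergodic by Lemma~\ref{lem:wm}, we conclude that $\nu=\lambda\times\lambda$.
\end{proof}

\begin{corollary}\label{cor:simple}
The model $S$ is simple, and $C(S)=\{S_t: t\in\Gamma\}$.
\end{corollary}

\begin{proof}
The theorem shows that $S$ is $2$-simple. Applied to the graph of an element of $C(S)$, it gives the centralizer. In an ergodic self-joining of higher order, group together the coordinates which are related by an element of $C(S)$. Representatives of the different groups are pairwise independent. Being rigid, $S$ has singular spectrum, so they are independent by Host's theorem.
\end{proof}

\begin{corollary}\label{cor:factors}
Let $\mathscr D$ be the set of integers $d\ge1$ which divide $q_n$ for all large $n$. The non-trivial factors of $S$ are exactly the $\sigma$-algebras $\mathscr F_d$ of $S_{1/d}$-invariant sets, $d\in\mathscr D$, and these are distinct. In particular, $S$ is prime if and only if no prime number divides all but finitely many of the $q_n$.
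\end{corollary}

\begin{proof}
If $d\in\mathscr D$, then $1/d\in\Gamma$. The automorphism $S_{1/d}$ generates a free action of $\ZZ/d\ZZ$, so $\mathscr F_d$ is a non-trivial factor whose fibers have $d$ points.

Conversely, by Veech's theorem it is enough to find the compact subgroups $K$ of $C(S)$. Write $Q=S_{t(Q)}$ for $Q\in K$. The homomorphism $Q\mapsto t(Q)$ is Borel, because by~\eqref{eq:St}
$$e^{2\pi it(Q)}=\lim_n\int_Xe^{2\pi i(u_n\circ Q-u_n)}\,d\lambda.$$
For each $Q$ we have $\|q_nt(Q)\|\to0$. By dominated convergence, the integral of $e^{2\pi iq_nt(Q)}$ against the Haar measure of $K$ tends to $1$. A non-trivial character has integral zero, so $q_nt(Q)=0$ for all $Q\in K$ once $n$ is large. Hence $K$ is generated by $S_{1/d}$ for some $d\in\mathscr D$.
\end{proof}

\section{Isomorphism theorem}

Let $M$ be a compact connected smooth manifold of dimension $m\ge2$, possibly with boundary. Let $\mu$ be a smooth volume of total mass one, preserved by an effective smooth circle action $(R_t)_{t\in\TT}$. By~\cite{FSW}, there is a continuous map
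$$\Psi:\TT\times[0,1]^{m-1}\to M,\qquad R_t\Psi(\theta,r)=\Psi(\theta+t,r),$$
which sends the Lebesgue measure to $\mu$ and restricts to a $C^\infty$ embedding of $\TT\times(0,1)^{m-1}$. For the disc, the sphere and the annulus these are the usual area coordinates. We use $(\theta,r)$ as coordinates on the image of this embedding, an open set of full measure, and we measure them with the supremum distance. For a homeomorphism $H$ of $M$, let $\osc(H,\delta)$ be the largest distance in $M$ between the images under $H\circ\Psi$ of two points at distance at most $\delta$. It tends to $0$ with $\delta$.

Let $\gamma:\TT\to[0,1]^{m-1}$ be the map which deals out the binary digits of $s$ cyclically to the $m-1$ coordinates, beginning with the first coordinate. For $m=2$ it is the identity of $[0,1)$. It sends the dyadic intervals of length $2^{-k(m-1)}$ into the dyadic cubes of side $2^{-k}$, and this correspondence between intervals and cubes is bijective. The first digit of the first coordinate of $\gamma(s)$ is $\chi(s)$. In what follows, $\eps$ and $\eps_n$ always denote powers of $1/2$.

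\begin{definition}
Let $\beta=p/q$. A $\mu$-preserving homeomorphism $h$ of $M$ is \emph{$(\beta,\eps)$-twisting} if, outside a set of measure at most $\eps$, the point $(\theta',r')=h(\theta,r)$ satisfies
$$\|\theta'-\theta-\beta\chi(q\theta)\|\le2/q,\qquad |r'-\gamma(q\theta)|\le\eps.$$
\end{definition}

\begin{lemma}\label{lem:twist}
For every $\eps$ and every $\beta=p/q$, there is a $\mu$-preserving $C^\infty$ diffeomorphism $h=h_{\beta,\eps}$ with the following properties.
\begin{itemize}
\item It commutes with $R_\beta$.
\item The $C^k$ norms of $h$ and $h^{-1}$ are at most $C(\eps,k)\,q^k$, where $C(\eps,k)$ does not depend on $\beta$.
\item Every $\mu$-preserving homeomorphism which is uniformly close enough to $h$ is $(\beta,\eps)$-twisting.
\end{itemize}
\end{lemma}

\begin{proof}
Let $2^{-j}=\eps/2$, and cut $[0,1]^m$ into cubes of side $2^{-j(m-1)}$. Let $I$ be a dyadic interval of that length, and $Q_I$ the cube of side $2^{-j}$ associated with it by $\gamma$. The sets $I\times[0,1]^{m-1}$ and $[0,1]\times Q_I$ consist of the same number of small cubes. So some permutation of the small cubes sends the first set to the second one for every $I$. We use the following standard consequence of Moser's theorem (see~\cite{AK,FW1}): a permutation of the cubes of a regular subdivision is realized, outside a set of arbitrarily small measure, by a volume-preserving $C^\infty$ diffeomorphism of $[0,1]^m$ equal to the identity near the boundary. Let $\varphi$ be such a diffeomorphism, with an exceptional set of measure at most $\eps/4$. Let $\psi$ be a smooth function with compact support in $(0,1)^{m-1}$, equal to the indicator function of $\{r:r_1\ge1/2\}$ outside a set of measure $\eps/4$. Neither $\varphi$ nor $\psi$ depends on $\beta$.

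Let $\varphi_q$ act on each cell $[i/q,(i+1)/q]\times[0,1]^{m-1}$ as $\varphi$ does in the coordinates $(q\theta-i,r)$. Choosing the representative $\beta\in[0,1)$, set
$$g(\theta,r):=(\theta+\beta\psi(r),r),\qquad h:=g\circ\varphi_q.$$
This map is supported in a compact part of the chart which depends only on $\eps$. It extends by the identity to $M$, and it has the first two properties.

The map $\varphi_q$ moves $\theta$ by at most $1/q$. Outside a set of measure $\eps/2$, the new coordinate $r'$ lies in the cube of side $\eps/2$ associated with $q\theta$, and $\psi(r')=\chi(q\theta)$. So $h$ satisfies the inequalities of the definition with $1/q$ and $\eps/2$ in place of $2/q$ and $\eps$, on a compact subset of the chart of measure at least $1-\eps$. The third property follows.
\end{proof}

\begin{theo}\label{thm:iso}
Let $(\alpha_n)$ be a fast sequence, with model $S$. Let $H_0$ be a $\mu$-preserving homeomorphism of $M$, and let $H_n=H_{n-1}\circ h_n$, where $h_n$ is $(\alpha_n,\eps_n)$-twisting. Assume that
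\begin{equation}\label{eq:conditions}
\sum_n\eps_n<\infty,\qquad q_n\ge\eps_n^{-m},\qquad \osc(H_{n-1},2\eps_n)\to0,
\end{equation}
and that $T_n:=H_nR_{\alpha_{n+1}}H_n^{-1}$ converges uniformly to a homeomorphism $T$. Then $(M,\mu,T)$ is isomorphic to $(X,\lambda,S)$.
\end{theo}

\begin{proof}
Let $(\theta_n,r_n)$ be the coordinates of $H_{n-1}^{-1}(z)$, regarded as functions of $z\in M$. Each $\theta_n$ is uniformly distributed, and $\theta_n\circ T_{n-1}=\theta_n+\alpha_n$. Since $H_{n-1}^{-1}=h_n\circ H_n^{-1}$, outside a set of measure $\eps_n$ we have
\begin{equation}\label{eq:theta}
\|\theta_n-f_n(\theta_{n+1})\|\le2/q_n,\qquad |r_n-\gamma(q_n\theta_{n+1})|\le\eps_n.
\end{equation}
The maps $\Phi_n:=u_n^{-1}\circ\theta_n$ send $\mu$ to $\lambda$. We show that they converge to an isomorphism.

\smallskip
\emph{Convergence.} Let $N_n$ be the set where~\eqref{eq:theta} fails, or where $\theta_n$ is within $2/q_n$ of $Z_n$. Then $\mu(N_n)\le\eps_n+16\kappa_n$, which is summable. We have $u_n\Phi_n=\theta_n$ and $u_n\Phi_{n+1}=f_n(\theta_{n+1})$. So Lemma~\ref{lem:coordinates}(a) gives, outside $N_n$,
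$$\|u_j\Phi_{n+1}-u_j\Phi_n\|\le2/q_n\qquad(j\le n).$$
Taking $j=1$, we see that $\Phi_n$ converges almost everywhere to a map $\Phi$, which sends $\mu$ to $\lambda$. Approximating by continuous functions, we get $F\circ\Phi_n\to F\circ\Phi$ in $L^2(\mu)$ for every $F\in L^2(X)$. In particular $u_j\Phi_n\to u_j\Phi$ in measure. Summing the previous inequalities over $n\ge j$, we obtain
\begin{equation}\label{eq:Phi}
\|u_j\Phi-\theta_j\|\le4/q_j\qquad\text{outside }\bigcup_{n\ge j}N_n.
\end{equation}

\emph{Equivariance.} For a bounded function $F$ on $X$,
$$F\circ\Phi_n\circ T_{n-1}=F_n(u_n+\alpha_n)\circ\Phi_n.$$
The left-hand side tends to $F\circ\Phi\circ T$ in $L^2(\mu)$, since $T_n\to T$ and all these maps preserve $\mu$. The right-hand side tends to $F\circ S\circ\Phi$, by~\eqref{eq:small}. Hence $\Phi\circ T=S\circ\Phi$.

\smallskip
\emph{Injectivity.} We have $z=H_{n-1}\Psi(\theta_n,r_n)$. Compare $z$ with the point
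$$z_n:=H_{n-1}\Psi\bigl(u_n\Phi,\ \gamma(q_nu_{n+1}\Phi)\bigr),$$
which is a function of $\Phi(z)$. By~\eqref{eq:Phi} and~\eqref{eq:conditions}, outside a set whose measure tends to $0$,
$$\|u_n\Phi-\theta_n\|\le4\eps_n^m\le2\eps_n,\qquad \|q_nu_{n+1}\Phi-q_n\theta_{n+1}\|\le4q_n/q_{n+1}\le4\eps_n^m.$$
As $q_n\theta_{n+1}$ is uniformly distributed, after removing a further set of measure $8\eps_n$ the points $q_nu_{n+1}\Phi$ and $q_n\theta_{n+1}$ lie in the same dyadic interval of length $\eps_n^{m-1}$. Their images under $\gamma$ are then within $\eps_n$ of each other. By~\eqref{eq:theta}, the distance from $z$ to $z_n$ is at most $\osc(H_{n-1},2\eps_n)$. Thus $z_n\to z$ in measure, and $\Phi$ generates the whole $\sigma$-algebra of $M$.
\end{proof}

\section{Smooth prime diffeomorphisms}

Let $\mathscr A_\alpha$ be the $C^\infty$ closure of the set of maps $HR_\alpha H^{-1}$, where $H$ runs over the $\mu$-preserving $C^\infty$ diffeomorphisms of $M$. Let $\mathscr L^*$ be the set of irrational numbers $\alpha$ such that, for every prime number $\ell$ and every $N$, there is a fraction $p/q$ with
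$$q\ge2,\qquad \ell\nmid q,\qquad \|\alpha-p/q\|<q^{-N}.$$
This is a dense $G_\delta$ set of Liouville numbers.

\begin{theo}\label{thm:smooth}
Let $M$ be a compact connected manifold of dimension at least two, with an effective smooth circle action preserving a smooth volume. Let $\alpha$ be a Liouville number. Then the diffeomorphisms which are weakly mixing, of rank one and simple are dense in $\mathscr A_\alpha$. If $\alpha\in\mathscr L^*$, those which are moreover prime are dense in $\mathscr A_\alpha$.
\end{theo}

\begin{proof}
Fix a $\mu$-preserving $C^\infty$ diffeomorphism $H_0$, an integer $k$ and $\eta>0$. Let $d_j$ denote the $C^j$ distance between two diffeomorphisms plus the $C^j$ distance between their inverses.

Suppose that $H_{n-1}$ has been constructed. Choose $\eps_n\le2^{-n}$ with $\osc(H_{n-1},2\eps_n)\le1/n$. For $\beta=p/q$, put $H:=H_{n-1}\circ h_{\beta,\eps_n}$. By Lemma~\ref{lem:twist}, the $C^{n+k+1}$ norm of $(t,z)\mapsto HR_tH^{-1}z$ is bounded by a polynomial in $q$. Moreover $HR_\beta H^{-1}=H_{n-1}R_\beta H_{n-1}^{-1}$. So there are constants $C_n$ and $c_n$, independent of $\beta$, such that
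\begin{equation}\label{eq:poly}
d_{n+k}\bigl(HR_\alpha H^{-1},H_{n-1}R_\beta H_{n-1}^{-1}\bigr)+d_{n+k}\bigl(H_{n-1}R_\beta H_{n-1}^{-1},H_{n-1}R_\alpha H_{n-1}^{-1}\bigr)
\end{equation}
is at most $C_nq^{c_n}\|\alpha-\beta\|$. Since $\alpha$ is a Liouville number, we can choose $\beta=\alpha_n=p_n/q_n$ such that
$$q_n\ge\max(q_{n-1}^2,\eps_n^{-m}),\qquad \|\alpha-\alpha_n\|\le q_n^{-4},\qquad C_nq_n^{c_n}\|\alpha-\alpha_n\|\le2^{-n}\eta,$$
where $q_0:=1$. We take for $H_n$ the corresponding map $H$.

By~\eqref{eq:poly}, the sequence $H_nR_\alpha H_n^{-1}$ converges in the $C^\infty$ topology to a diffeomorphism $T\in\mathscr A_\alpha$ with $d_k(T,H_0R_\alpha H_0^{-1})\le\eta$. The sequence $T_{n-1}=H_{n-1}R_{\alpha_n}H_{n-1}^{-1}$ has the same limit. By Theorem~\ref{thm:iso}, $T$ is isomorphic to the model of the fast sequence $(\alpha_n)$. The first assertion now follows from Lemma~\ref{lem:wm} and Corollary~\ref{cor:simple}.

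If $\alpha\in\mathscr L^*$, fix a sequence $(\ell_n)$ of prime numbers in which every prime number occurs infinitely often. At step $n$ we can also require that $\ell_n\nmid q_n$. Then $T$ is prime by Corollary~\ref{cor:factors}.
\end{proof}

\begin{corollary}\label{cor:disc}
The disc, the sphere and the annulus carry area-preserving $C^\infty$ diffeomorphisms which are weakly mixing, simple and prime. These can be taken arbitrarily $C^\infty$-close to any rotation.
\end{corollary}

\begin{proof}
The set $\mathscr L^*$ is dense, and $R_\alpha\in\mathscr A_\alpha$.
\end{proof}

The arithmetic condition cannot be avoided within this method. Consider any construction in which $h_n$ commutes with $R_{\alpha_n}$, and suppose that a prime number $\ell$ divides $q_n$ for all $n\ge n_0$. Then the limit commutes with $H_{n_0-1}R_{1/\ell}H_{n_0-1}^{-1}$, so it is not prime. For our examples such symmetries account for all the factors, which gives the following.

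\begin{corollary}\label{cor:noprime}
For $\alpha=\sum_{k\ge1}2^{-k!}$, the set $\mathscr A_\alpha$ contains weakly mixing simple diffeomorphisms none of whose non-trivial factors is prime.
\end{corollary}

\begin{proof}
In the proof of Theorem~\ref{thm:smooth}, take the $\alpha_n$ among the partial sums of the series. Then $\mathscr D$ is the set of powers of $2$, and each $\mathscr F_d$ strictly contains the non-trivial factor $\mathscr F_{2d}$.
\end{proof}

\section{Real-analytic examples}

Theorem~\ref{thm:iso} only constrains the conjugacies approximately, and outside sets of small measure. It therefore applies to analytic constructions as well. On the torus we use shears, as in~\cite{BK}.

\begin{theo}\label{thm:torus}
There is an area-preserving real-analytic diffeomorphism of $\TT^2$ which is weakly mixing, of rank one, simple and prime.
\end{theo}

\begin{proof}
Let $R_t(\theta,r)=(\theta+t,r)$. Given $\beta=p/q\in[0,1)$ and $\eps$, put $\delta:=\min(\eps/10,1/2q)$. Choose real trigonometric polynomials $a$ and $b$ such that $|a(r)-r|\le\delta$ on $[\delta,1-\delta]$, and $|b-\chi|\le\delta$ outside the $\delta$-neighborhood of $\{0,1/2\}$. Define $h(\theta,r)=(\theta',r')$ by three successive shears:
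$$\tilde\theta=\theta-a(r)/q,\qquad r'=r+q\tilde\theta,\qquad \theta'=\tilde\theta+\beta\,b(r').$$
This map preserves the area and commutes with $R_\beta$. Both $h$ and $h^{-1}$ lift to entire maps of $\CC^2$. Suppose that $r\in[\delta,1-\delta]$ and that $q\theta$ is at distance more than $2\delta$ from $\{0,1/2\}$. Then $r'$ is within $\delta$ of $q\theta$, and
$$\|\theta'-\theta-\beta\chi(q\theta)\|\le(1+\delta)/q+\delta\le2/q.$$
So $h$ is $(\beta,\eps)$-twisting.

Start with $H_0=\Id$, $\eps_1=1/2$ and $\alpha_1=1/5$. At step $n$, let $h_n$ be the above map for $(\alpha_n,\eps_n)$, and let $H_n=H_{n-1}\circ h_n$. Choose $\eps_{n+1}\le2^{-n-1}$ with $\osc(H_n,2\eps_{n+1})\le1/n$. Then choose $\alpha_{n+1}$ with a prime denominator $q_{n+1}\ge\max(q_n^2,\eps_{n+1}^{-2})$ and with $\|\alpha_{n+1}-\alpha_n\|\le q_n^{-4}/2$. We take it so close to $\alpha_n$ that the lifts of $T_n^{\pm1}=H_nR_{\pm\alpha_{n+1}}H_n^{-1}$ and of $T_{n-1}^{\pm1}=H_nR_{\pm\alpha_n}H_n^{-1}$ differ by at most $2^{-n}$ on the ball of radius $n$ in $\CC^2$. The sequence $(\alpha_n)$ is fast, and $T_n$ converges to a real-analytic diffeomorphism. We conclude by Theorem~\ref{thm:iso}, Lemma~\ref{lem:wm} and Corollaries~\ref{cor:simple} and~\ref{cor:factors}.
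\end{proof}

Let now $M$ be the sphere, the disc or the annulus, and let $\mathscr H$ be its group of symplectic homeomorphisms, with the $C^0$ topology. We recall Berger's principle~\cite{Berger} (see also~\cite{Delaporte}), in our numbering. Suppose that to each $H\in\mathscr H$ and each rational $\beta\in\TT$ are attached a number $\rho(H,\beta)>0$ and an open set $U(H,\beta)\subset\mathscr H$. Suppose that $U(H,\beta)$ contains some $H'$ such that $H^{-1}H'$ commutes with $R_\beta$. Call a sequence $(H_n,\alpha_n)$ \emph{admissible} if $H_0=\Id$, $\alpha_1=0$, and for all $n\ge1$
\begin{itemize}
\item $H_n\in U(H_{n-1},\alpha_n)$, and $H_{n-1}^{-1}H_n$ commutes with $R_{\alpha_n}$;
\item $\alpha_{n+1}$ is rational, and $0<\|\alpha_{n+1}-\alpha_n\|<\rho(H_n,\alpha_n)$.
\end{itemize}
Assume that, for every admissible sequence, $H_nR_{\alpha_{n+1}}H_n^{-1}$ converges in $\mathscr H$ to a map having a given property, invariant under measure-theoretic isomorphism. The principle asserts that some real-analytic symplectomorphism of $M$ then has this property.

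\begin{theo}\label{thm:sphere}
The sphere, the disc and the annulus carry area-preserving real-analytic diffeomorphisms which are weakly mixing, of rank one and simple.
\end{theo}

\begin{proof}
Let $\eps(q)$ be the smallest power of $1/2$ with $q\,\eps(q)^2\ge1$, so that $\eps(q)\le2q^{-1/2}$. For $\beta=p/q$, let $U(H,\beta)$ be an open neighborhood of $H\circ h_{\beta,\eps(q)}$, so small that $H^{-1}H'$ is $(\beta,\eps(q))$-twisting for each of its elements $H'$. It exists by Lemma~\ref{lem:twist}. If $\beta'=p'/q'$ differs from $\beta$ and tends to $\beta$, then $q'\to\infty$. So we can choose $\rho(H,\beta)\le q^{-4}/2$ such that $0<\|\beta'-\beta\|<\rho(H,\beta)$ implies
$$q'\ge2q^2,\qquad \osc(H,2\eps(q'))\le1/q,\qquad d_0\bigl(HR_{\beta'}H^{-1},HR_\beta H^{-1}\bigr)\le1/q.$$
For every admissible sequence, the maps $T_n$ then converge in $\mathscr H$. The sequence $(\alpha_n)_{n\ge2}$ is fast, and~\eqref{eq:conditions} holds with $\eps_n=\eps(q_n)$. By Theorem~\ref{thm:iso}, started at $H_1$, the limit is isomorphic to a model. It is therefore weakly mixing, of rank one and simple, and Berger's principle applies.
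\end{proof}

In this form the principle gives no control on the divisors of the $q_n$. This is why primeness is missing from the last statement.

\end{document}
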